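\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bDelta}{\mathbf{\Delta}}
\newcommand{\bGamma}{\mathbf{\Gamma}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\res}{\upharpoonright}

\begin{document}

\title{When Will an Equivalence Relation with All Suslin Classes be Suslin?}
\author{Claude}
\date{Autonomous unpublished manuscript}

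\begin{abstract}
In $\ZF + \AD + \DC_\bbR$, Woodin's axiom $\AD^+$ is equivalent to the statement that every thin equivalence relation on $\bbR$ with all Suslin classes is Suslin. In the same theory, if the self-dual part of an inductive-like pointclass consists of Suslin sets, then so does the whole pointclass. No larger Suslin cardinal, $\infty$-Borel representation, or ordinal determinacy is assumed. This settles the inductive-like case of the problem whether $\AD + \DC_\bbR$ implies $\AD^+$. The full problem is not settled here.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

Chan and Magidor \cite{CM}, continuing \cite{KSZ}, \cite{Chan}, and \cite{Drucker}, asked when the simplicity of the classes of an equivalence relation passes to the relation itself. They showed that a relation with all Borel classes is Borel on a large set, provided that it and certain sets projective in it have good tree representations. For relations in $L(\bbR)$ they obtained the trees from large cardinals. For arbitrary relations they obtained them from $\AD_\bbR$. How many trees are supplied by $\AD$ alone is a basic open problem, and it is the subject of this paper.

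A set of reals is Suslin if it is the projection of a tree on $\omega \times \lambda$ for some ordinal $\lambda$. The problem can be approached through the question of \cite{CM}, with Suslin sets in place of Borel sets:

\begin{question}\label{first question}
Assume $\AD$. If every class of an equivalence relation $E$ on $\bbR$ is Suslin, must $E$ be Suslin?
\end{question}

In this form the answer is negative whenever there is a set $B$ which is not Suslin, as there is in $L(\bbR)$. Simply join $(x,0)$ to $(x,1)$ for each $x \in B$. This example uses a perfect set of classes. An equivalence relation is thin if it has no perfect set of pairwise inequivalent elements.

\begin{question}\label{thin question}
Assume $\ZF + \AD + \DC_\bbR$. Is every thin equivalence relation with all Suslin classes Suslin?
\end{question}

The answer is positive under Woodin's axiom $\AD^+$ (Definition \ref{AD+}). This axiom holds in every known model of $\AD$. It yields a good deal that is not known to follow from $\AD$, such as the Ramsey property for all sets and a perfect set theorem for all equivalence relations. See \cite{Larson} and \cite{CK}. Behind Question \ref{thin question} there is therefore a much better known question:

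\begin{question}\label{Woodin question}
(Woodin) Does $\ZF + \AD + \DC_\bbR$ imply $\AD^+$?
\end{question}

By a theorem of Steel and Woodin (Fact \ref{Steel-Woodin}), $\AD^+$ fails exactly when the supremum $\kappa$ of the Suslin cardinals is less than $\Theta$ and is not a Suslin cardinal. So one has to build a tree on $\kappa$, knowing only that there are trees below $\kappa$. The known constructions use additional information at or above $\kappa$. This may be a larger Suslin cardinal (see \cite{Jackson}), the axiom $\AD^+$ itself (see \cite{Ketchersid}), or the fine structure of the model, as in \cite{MS}.

In a model of $\AD^+$ in which not every set is Suslin, the first pointclass beyond the Suslin and co-Suslin sets is inductive-like. That is, it is closed under both real quantifiers and has the prewellordering property. A natural candidate for a counterexample to Question \ref{Woodin question} is a model of the same shape in which this pointclass has no scales. The main result rules out such models. It also shows that Questions \ref{thin question} and \ref{Woodin question} are the same question.

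\medskip
\noindent\textbf{Theorem \ref{main theorem}.} \textit{Assume $\ZF + \AD + \DC_\bbR$. The following are equivalent:}

\textit{(i) $\AD^+$.}

\textit{(ii) Every thin equivalence relation on $\bbR$ with all Suslin classes is Suslin.}

\textit{(iii) If $\bbR$ is partitioned into a wellordered family of Suslin and co-Suslin sets, then every union of pieces is Suslin.}

\textit{(iv) Either every set is Suslin, or the Suslin and co-Suslin sets form the self-dual part of an inductive-like pointclass.}

\medskip
\noindent\textbf{Corollary \ref{inductive-like corollary}.} \textit{Assume $\ZF + \AD + \DC_\bbR$. If $\bGamma$ is inductive-like and every set in $\bGamma \cap \check\bGamma$ is Suslin, then every set in $\bGamma$ is Suslin.}

\medskip
The corollary was known when there is a Suslin set beyond $\bGamma$. The point is that nothing is assumed about the sets outside $\bGamma \cap \check\bGamma$ except their determinacy. The theorem does not answer Question \ref{Woodin question}. What remains open is whether a partition violating (iii) can exist.

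Several ingredients of the proof are adapted from Woodin's theory of $\infty$-Borel sets, for which see \cite{Larson}, \cite{Ketchersid}, and \cite{CK}. The antichain argument in Lemma \ref{local codes} comes from his proof that $\infty$-Borel codes can be localized. The game of Section \ref{The Game} is a form of his construction of strong $\infty$-Borel codes by a Martin measure ultraproduct, and the use of an ordinal game to turn such a code into a tree is also his. The new ingredient is a compactness theorem for sequences of bounded subsets of $\kappa$. It is applied twice, first to codes and then to trees. It allows the ordinal game at $\kappa$, which is not known to be determined, to be replaced by games below $\kappa$, which are.

Section \ref{Basics} collects the definitions and the published results that are used. Section \ref{Compactness} proves the compactness theorem. Section \ref{Codes} produces $\infty$-Borel codes for a well-founded relation of rank $\kappa$. Section \ref{The Game} converts fewer than $\kappa$ codes at a time into trees of controlled size. Section \ref{Main} assembles these trees and proves the results above.

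\section{Basics}\label{Basics}

Here $\bbR$ denotes ${}^\omega\omega$. Finite and countable products of $\bbR$ and $\omega$ are recursively identified with subsets of $\bbR$ in the usual way. Every real $r$ codes a Lipschitz function $f_r$, every Lipschitz function has a code, and $(r,x) \mapsto f_r(x)$ is recursive. Write $A \leq_L B$ if $A = f_r^{-1}[B]$ for some $r$. Write $\neg A$ for $\bbR \setminus A$, and $N_s$ for the basic open set given by $s \in {}^{<\omega}\omega$. The ordinal $\Theta$ is the least nonzero ordinal which is not a surjective image of $\bbR$.

\begin{definition}
If $T$ is a tree on $\omega \times \lambda$, then $T^x = \{u : (x \res |u|, u) \in T\}$ and $p[T] = \{x : T^x \text{ has an infinite branch}\}$. The sets of this form are the $\lambda$-Suslin sets, and $S(\lambda)$ is the class of all of them. An infinite cardinal $\lambda$ is a Suslin cardinal if some $\lambda$-Suslin set is not $\lambda'$-Suslin for any $\lambda' < \lambda$.
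\end{definition}

\begin{definition}
Pointclasses are closed under continuous preimages. A pointclass $\bGamma$ is inductive-like if it is not self-dual, is closed under finite unions, finite intersections, $\exists^\bbR$, and $\forall^\bbR$, and has the prewellordering property. Its self-dual part is $\bGamma \cap \check\bGamma$. The scale property is not part of the definition.
\end{definition}

\begin{definition}\label{code}
A code of length $\lambda$ is a sequence $S = (S_c : c < \lambda)$ in which each $S_c$ is either $(0,s)$ with $s \in {}^{<\omega}\omega$, or $(1,u)$ with $u \subseteq c$. Define by recursion
$$B^S_c = N_s \quad \text{if } S_c = (0,s), \qquad\qquad B^S_c = \neg \bigcup_{c' \in u} B^S_{c'} \quad \text{if } S_c = (1,u).$$
The sets $B^S_c$ are said to be generated by $S$. A set is $\infty$-Borel if it is generated by some code.
\end{definition}

\begin{definition}\label{AD+}
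A set $B \subseteq \bbR$ is ${<}\Theta$-determined if for every $\lambda < \Theta$ and every continuous $f : {}^\omega\lambda \to \bbR$, the game on $\lambda$ with payoff $f^{-1}[B]$ is determined. $\AD^+$ asserts that $\DC_\bbR$ holds and that every set of reals is $\infty$-Borel and ${<}\Theta$-determined.
\end{definition}

The following facts are theorems of $\ZF + \AD + \DC_\bbR$. Some of the sources assume $\DC$. That form applies inside the models $L(B,\bbR)$, for $B \subseteq \bbR$, which satisfy $\DC$ when $\DC_\bbR$ holds.

\begin{fact}\label{basic facts}
(i) (Wadge) For all $A, B \subseteq \bbR$, either $A \leq_L B$ or $\neg B \leq_L A$.

(ii) Every wellorderable set of reals is countable.

(iii) (Kunen, Martin) A $\lambda$-Suslin well-founded relation has rank less than $\lambda^+$.

(iv) (Martin) The cone filter on the Turing degrees is a countably complete ultrafilter. Every subset of ${}^\omega 2$ which is cofinal in the Turing degrees contains $[P]$ for some pointed perfect tree $P$. For such a $P$, the set $[P]$ has a member of every degree above $P$.
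\end{fact}

\begin{proof}
See \cite{Moschovakis} and \cite{Jackson}, and \cite{MSS} for (iv).
\end{proof}

The phrase ``for almost all $d$'' will refer to the cone filter. If $A \subseteq \bbR$ and $\pi : A \to \kappa$, let $\leq^\beta_\pi$ be the relation $\{(a,b) \in A^2 : \pi(a) \leq \pi(b) < \beta\}$.

\begin{fact}\label{coding}
(Uniform coding lemma) Suppose $\pi : A \to \kappa$ is onto. There is a map $e \mapsto X_e$ from $\bbR$ onto $\mathscr{P}(\kappa)$, definable from $\pi$, so that for each $\beta < \kappa$ the set $\{(e,a) : a \in A \wedge \pi(a) \in X_e \cap \beta\}$ is projective in $\leq^\beta_\pi$.
\end{fact}

\begin{proof}
Let $Q_\xi = \pi^{-1}[\{\xi\}]$ and $Q_{<\xi} = \pi^{-1}[\xi]$. Let $U_e(\cdot,\cdot)$ be the universal $\Sigma^1_1$ operator in two set parameters. The uniform coding lemma (\cite{KW}, Section 3) says that for every $Z \subseteq A \times \bbR$ there is an $e$ so that for all $\xi$, the set $U_e(Q_{<\xi},Q_\xi) \cap (Q_\xi \times \bbR)$ is contained in $Z$, and is nonempty if $Z \cap (Q_\xi \times \bbR)$ is. Let $X_e$ be the set of $\xi$ for which $U_e(Q_{<\xi},Q_\xi) \cap (Q_\xi \times \bbR) \neq \emptyset$. Given $X \subseteq \kappa$, apply the lemma to $Z = \pi^{-1}[X] \times \bbR$.
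\end{proof}

\begin{fact}\label{ordinal determinacy}
Every Suslin and co-Suslin set is ${<}\Theta$-determined.
\end{fact}

\begin{proof}
See \cite{KKMW}, or \cite{Jackson}, Section 2.
\end{proof}

\begin{fact}\label{limit of Suslin}
Let $\kappa < \Theta$ be a limit of Suslin cardinals and let $\bDelta_\kappa = \bigcup_{\lambda < \kappa} S(\lambda)$.

(i) $\bDelta_\kappa$ is a pointclass closed under Boolean operations and real quantifiers. Every well-founded relation in $\bDelta_\kappa$ has rank less than $\kappa$.

(ii) The lengths of the prewellorderings of $\bbR$ in $\bDelta_\kappa$ are cofinal in $\kappa$.

(iii) $\bDelta_\kappa$ is not closed under wellordered unions.
\end{fact}

\begin{proof}
Each $S(\lambda)$ is closed under finite unions and $\exists^\bbR$. If $A \in S(\lambda)$ and $B \in \bDelta_\kappa \setminus S(\lambda)$, then $\neg A \leq_L B$ by Wadge's lemma. Together with the Kunen--Martin theorem this gives (i). For (ii), see \cite{Kechris} and \cite{Jackson}, Section 3.

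Since $\kappa < \Theta$, (i) shows that $\bDelta_\kappa \neq \mathscr{P}(\bbR)$. If the supremum of the Wadge ranks in $\bDelta_\kappa$ has countable cofinality, then $\bDelta_\kappa$ is not closed under countable unions. Otherwise it is the self-dual part of a non-self-dual pointclass $\bGamma$ with the prewellordering property (\cite{KSS}, \cite{Steel}; see \cite{Jackson}, Section 2). A set in $\bGamma \setminus \bDelta_\kappa$ is the union of the initial segments of a $\bGamma$-norm on it, and these lie in $\bDelta_\kappa$. This gives (iii).
\end{proof}

\begin{fact}\label{closure under unions}
An inductive-like pointclass is closed under wellordered unions.
\end{fact}

\begin{proof}
See \cite{Jackson}, Section 2.
\end{proof}

\begin{fact}\label{Steel-Woodin}
(Steel, Woodin) The set of Suslin cardinals is closed below its supremum. $\AD^+$ holds if and only if this set is closed below $\Theta$.
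\end{fact}

\begin{proof}
See \cite{Jackson}, Section 3, and \cite{Ketchersid}, Theorem 7.2. Also see \cite{Larson}.
\end{proof}

\begin{fact}\label{consequences of AD+}
Assume $\AD^+$.

(i) Either every set is Suslin, or there is a largest Suslin cardinal $\kappa$ and $S(\kappa)$ is inductive-like. In particular, wellordered unions of Suslin sets are Suslin.

(ii) (Woodin) The quotient of a thin equivalence relation on $\bbR$ is wellorderable.
\end{fact}

\begin{proof}
For (i), see \cite{Jackson}, Section 3, and \cite{Larson}, and apply Fact \ref{closure under unions}. For (ii), see \cite{CK}.
\end{proof}

\section{Gluing and Compactness}\label{Compactness}

\begin{definition}\label{gluing}
A pointclass $\bDelta$ has the gluing property if whenever $(P_\xi : \xi < \gamma)$ is a partition of $\bbR$ into sets in $\bDelta$ and $Y \subseteq \gamma$, the set $\bigcup_{\xi \in Y} P_\xi$ belongs to $\bDelta$. Empty pieces are allowed.
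\end{definition}

Throughout Sections \ref{Compactness}, \ref{Codes}, and \ref{The Game}, the following assumptions are in force:
\begin{quote}
$\ZF + \AD + \DC$ holds, $\kappa < \Theta$ is a limit of Suslin cardinals, and $\bDelta = \bDelta_\kappa$ has the gluing property.
\end{quote}
The goal is to show that $\kappa$ is a Suslin cardinal. Note that $\kappa$ is an uncountable limit cardinal.

\begin{lemma}\label{regular}
(i) $\kappa$ is regular, and $\bDelta$ is closed under wellordered unions of length less than $\kappa$.

(ii) There is a set $A \subseteq \bbR$ and a surjection $\pi : A \to \kappa$ so that $\leq^\beta_\pi$ belongs to $\bDelta$ for every $\beta < \kappa$.

(iii) $\bbR$ cannot be partitioned into $\kappa$ many nonempty sets in $\bDelta$.
\end{lemma}

\begin{proof}
By Fact \ref{limit of Suslin}(iii), there is a least $\rho$ for which some sequence $(A_\xi : \xi < \rho)$ of sets in $\bDelta$ has its union outside $\bDelta$. By minimality, $\rho$ is an infinite regular cardinal.

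Suppose $\rho < \kappa$. By Fact \ref{limit of Suslin}(ii), there is a surjection $g : \bbR \to \rho$ whose fibers are in $\bDelta$. The sets $g^{-1}[\{\xi\}] \times A_\xi$ and $g^{-1}[\{\xi\}] \times \neg A_\xi$ form a wellordered partition of $\bbR^2$. By gluing, $\{(u,x) : x \in A_{g(u)}\} \in \bDelta$. The projection of this set is $\bigcup_{\xi < \rho} A_\xi$, which is a contradiction. So $\rho \geq \kappa$.

The sets $A_\xi \setminus \bigcup_{\zeta < \xi} A_\zeta$ belong to $\bDelta$. By minimality, $\rho$ many of them are nonempty. List these as $(Q_\xi : \xi < \rho)$. For infinite $\beta < \rho$, the relation $\bigcup_{\xi < \zeta < \beta} Q_\xi \times Q_\zeta$ is a union of fewer than $\rho$ sets in $\bDelta$, so it is in $\bDelta$. It is well-founded of rank $\beta$, so $\beta < \kappa$. Hence $\rho = \kappa$, which proves (i). For (ii), let $\pi(a) = \xi$ when $a \in Q_\xi$.

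If $(P_\xi : \xi < \kappa)$ were a partition as in (iii), then the sets $P_\xi \times P_\zeta$ would partition $\bbR^2$. By gluing, $\bigcup_{\xi < \zeta} P_\xi \times P_\zeta$ would be a well-founded relation of rank $\kappa$ in $\bDelta$. This contradicts Fact \ref{limit of Suslin}(i).
\end{proof}

Fix $\pi$ as in the lemma, and fix the map $e \mapsto X_e$ given by Fact \ref{coding}.

\begin{definition}\label{bounded}
For $\omega \leq \beta < \kappa$, let $\mathfrak{A}_\beta$ be the structure with the three sorts $\bbR$, $\beta$, and $\mathscr{P}(\beta)$ and the following relations: all finitary relations on $\bbR$ which belong to $\bDelta$, all finitary relations on $\beta$, and the relations
$$\xi \in Y, \qquad x(m) = n, \qquad \pi(a) = \xi, \qquad Y = X_e \cap \beta.$$
A property is bounded if it is definable with parameters in some $\mathfrak{A}_\beta$.
\end{definition}

A pairing function on $\beta$ is available in $\mathfrak{A}_\beta$. So $\omega$-sequences from $\beta$, trees on $\omega \times \beta$, codes of length at most $\beta$, and sequences of at most $\beta$ such objects can all be treated as elements of $\mathscr{P}(\beta)$. This will be done without comment.

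\begin{lemma}\label{bounded is Delta}
Every set of reals defined by a bounded property belongs to $\bDelta$. Every relation in $\bDelta$ with nonempty sections is uniformized by a function whose graph is in $\bDelta$.
\end{lemma}

\begin{proof}
Represent $\xi < \beta$ by the reals $a$ with $\pi(a) = \xi$. Represent $Y \subseteq \beta$ by the reals $e$ with $X_e \cap \beta = Y$. Each relation of $\mathfrak{A}_\beta$ then becomes a relation in $\bDelta$. For relations on $\beta$ and for $x(m) = n$, this holds by Lemma \ref{regular}(i). For the others it holds by Lemma \ref{regular}(ii) and Fact \ref{coding}. All quantifiers become real quantifiers, and the first statement follows.

A relation in $\bDelta$ is the projection of a tree on $\omega \times \omega \times \lambda$ for some $\lambda < \kappa$. The uniformization given by leftmost branches is defined by a bounded property.
\end{proof}

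\begin{theorem}\label{compactness}
Let $(\lambda_\xi : \xi < \kappa)$ be a sequence of ordinals less than $\kappa$. Call $(Y_\xi : \xi < \kappa)$ a candidate if $Y_\xi \subseteq \lambda_\xi$ for all $\xi$. For each $\beta < \kappa$, let $\Phi_\beta$ be a bounded property of $(Y_\xi : \xi \leq \beta)$.

Suppose that for every $\lambda < \kappa$, some candidate satisfies $\Phi_\beta$ for all $\beta < \lambda$. Then some candidate satisfies $\Phi_\beta$ for all $\beta < \kappa$.
\end{theorem}

\begin{proof}
Lay out consecutive intervals of ordinals of lengths $\lambda_\xi$. Since $\kappa$ is regular, fewer than $\kappa$ of these intervals are always bounded in $\kappa$. By restricting $X_e$ to the intervals, each real $e$ determines a candidate, and every candidate arises in this way. Let $F_\beta$ be the set of $e$ whose candidate fails $\Phi_\beta$. By Lemma \ref{bounded is Delta}, $F_\beta \in \bDelta$.

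Suppose that no candidate satisfies every $\Phi_\beta$. Then the sets $P_\beta = F_\beta \setminus \bigcup_{\zeta < \beta} F_\zeta$ partition $\bbR$. They belong to $\bDelta$ by Lemma \ref{regular}(i). For each $\lambda < \kappa$ there is a real outside $\bigcup_{\beta < \lambda} F_\beta$. Hence $P_\beta \neq \emptyset$ for unboundedly many $\beta$, and so for $\kappa$ many $\beta$. This contradicts Lemma \ref{regular}(iii).
\end{proof}

The bounds $\lambda_\xi$ must be fixed before $\lambda$ is given. A tree for a set high in $\bDelta$ gives representations of the lower sets, but their size depends on the high set. The next two sections produce representations whose size does not.

\section{Codes for a Long Well-founded Relation}\label{Codes}

For codes $S$ of length at most some fixed $\beta < \kappa$, the statement $x \in B^S_c$ is a bounded property of $(x,S,c)$. It says that $c$ belongs to a set of indices which obeys the recursion of Definition \ref{code} at $x$. In particular, every set generated by a code of length less than $\kappa$ is in $\bDelta$.

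\begin{definition}
Let $Z$ be a set of ordinals and let $\nu$ be an uncountable regular cardinal of $\HOD_Z$. Then $\bbB^\nu_Z$ is the family of sets generated by an $\OD_Z$ code of length less than $\nu$.
\end{definition}

The family $\bbB^\nu_Z$ is closed under complements. It is closed under unions of $\OD_Z$ sequences of length less than $\nu$: take the least code in $\HOD_Z$ for each term, and concatenate. It is closed under preimages by recursive functions, since the preimage of a basic open set is a definable countable union of basic open sets. Hence it is also closed under products.

\begin{lemma}\label{local codes}
For every $\lambda < \kappa$ there is a sequence $((S^\beta, t^\beta) : \omega \leq \beta < \lambda)$ with the following property. For each $\beta$, $S^\beta$ is a code of length less than $\beta^+$, $t^\beta$ is a function from $\beta$ to the length of $S^\beta$, and the sets $B^{S^\beta}_{t^\beta(\xi)}$ for $\xi < \beta$ are nonempty and pairwise disjoint.
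\end{lemma}

\begin{proof}
Assume $\lambda$ is infinite. Let $U$ be the set of $e$ so that $X_e \cap \lambda^+$ describes a pair $(S,c)$, where $S$ is a code of length at most $\lambda^+$ and $e \notin B^S_c$. Then $U \in \bDelta$. By diagonalization, $U$ is not generated by any code of length at most $\lambda^+$. Fix a tree $T$ on some $\omega \times \gamma$ with $p[T] = U$.

Let $\omega \leq \beta < \lambda$. Let $\nu$ be the least cardinal of $\HOD_T$ above $\beta$, so that $\nu \leq \beta^+$. Write $\bbB$ for $\bbB^\nu_T$.

\medskip
\noindent\underline{Claim}: There is an $\OD_T$ sequence of $\beta$ many pairwise disjoint nonempty sets in $\bbB$.

Proof of Claim: Suppose not. Let $(C_\xi)$ be an $\OD_T$ sequence of sets in $\bbB$, of any ordinal length. Let $\xi_0 < \xi_1 < \cdots$ enumerate the indices $\xi$ with $C_\xi \not\subseteq \bigcup_{\zeta < \xi} C_\zeta$. This enumeration has length less than $\beta$, since otherwise the sets $C_{\xi_i} \setminus \bigcup_{j < i} C_{\xi_j}$ for $i < \beta$ would witness the Claim. So $\bigcup_\xi C_\xi \in \bbB$. Thus $\bbB$ is closed under all $\OD_T$ wellordered unions and intersections.

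For $u \in {}^{<\omega}\gamma$ and ordinals $\alpha$, define
$$W_{u,\alpha} = \{x : u \notin T^x\} \cup \bigcap_{\xi < \gamma} \ \bigcup_{\alpha' < \alpha} W_{u^\frown\xi,\alpha'}.$$
By induction on $\alpha$, every $W_{u,\alpha}$ is in $\bbB$. The tree $T^x$ is well-founded if and only if $x \in W_{\emptyset,\alpha}$ for some $\alpha < \gamma^+$. So $U \in \bbB$, contrary to the choice of $U$. This proves the Claim.

\medskip
Concatenating codes for the sets in the Claim gives a pair $(S^\beta,t^\beta) \in \HOD_T$ as required. Take the least such pair in the canonical wellordering of $\HOD_T$. The same $T$ serves for all $\beta < \lambda$, so this defines the whole sequence.
\end{proof}

\begin{theorem}\label{global codes}
There is a sequence $((S_\xi, b_\xi) : \xi < \kappa)$, where each $S_\xi$ is a code of length less than $\kappa$, so that the sets $R_\xi = B^{S_\xi}_{b_\xi}$ are binary relations on $\bbR$ and $R = \bigcup_{\xi < \kappa} R_\xi$ is well-founded of rank $\kappa$.
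\end{theorem}

\begin{proof}
The requirement on $(S^\beta,t^\beta)$ in Lemma \ref{local codes} is a bounded property of a subset of $\beta^+$. By Theorem \ref{compactness}, there is a sequence $((S^\beta,t^\beta) : \omega \leq \beta < \kappa)$ which meets all these requirements. Let $Z$ be a set of ordinals coding this sequence, and write $\bbB$ for $\bbB^\kappa_Z$. Note that $\bbB \subseteq \bDelta$.

For infinite $\beta < \kappa$, let
$$C_\beta = \bigcup_{\xi < \zeta < \beta} B^{S^\beta}_{t^\beta(\xi)} \times B^{S^\beta}_{t^\beta(\zeta)}.$$
For finite $\beta$, let $C_\beta = \emptyset$. Each $C_\beta$ is in $\bbB$. For infinite $\beta$ it is a well-founded relation of rank $\beta$.

\medskip
\noindent\underline{Claim 1}: For every $B \in \bDelta$ there is a $\beta < \kappa$ with $B \leq_L C_\beta$.

Proof of Claim 1: Put $(r,x)$ below $(r,y)$ when $f_r^{-1}[\neg B]$ is a well-founded relation containing $(x,y)$. This is a well-founded relation in $\bDelta$, so its rank is less than $\kappa$. If $\beta$ is infinite and exceeds this rank, then $C_\beta \not\leq_L \neg B$. By Wadge's lemma, $B \leq_L C_\beta$. This proves Claim 1.

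\medskip
For $\beta < \kappa$ and $r \in \bbR$, define $J_\beta(r) \in {}^\omega 2$ by
$$J_\beta(r)(n) = 1 \iff f_r(n^\frown r) \in C_\beta.$$
The graph $G_\beta$ of $J_\beta$ is in $\bbB$, by the closure properties of $\bbB$. So is $G_\beta \setminus \bigcup_{\zeta < \beta} G_\zeta$.

\medskip
\noindent\underline{Claim 2}: $G_\beta \setminus \bigcup_{\zeta < \beta} G_\zeta$ is nonempty for unboundedly many $\beta < \kappa$.

Proof of Claim 2: Fix $\beta < \kappa$. For each $r$, the set $\{J_\zeta(r) : \zeta < \beta\}$ is wellorderable and hence countable. So the relation $(\bbR \times {}^\omega 2) \setminus \bigcup_{\zeta < \beta} G_\zeta$ has nonempty sections. It is in $\bDelta$, so it is uniformized by a function $F$ with graph in $\bDelta$. Let
$$B = \{n^\frown r : F(r)(n) = 1\}.$$
By Claim 1, there are $\gamma < \kappa$ and a real $r$ with $B = f_r^{-1}[C_\gamma]$. For this $r$, one has $J_\gamma(r) = F(r)$. The least $\gamma'$ with $(r,F(r)) \in G_{\gamma'}$ therefore exists, and it is at least $\beta$. This proves Claim 2.

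\medskip
List the nonempty sets in Claim 2 as $(D_\xi : \xi < \kappa)$. This is an $\OD_Z$ sequence of pairwise disjoint sets in $\bbB$. Let
$$R_\xi = \Big( \bigcup_{\zeta < \xi} D_\zeta \Big) \times D_\xi.$$
Then $R_\xi \in \bbB$, and $\bigcup_{\xi < \kappa} R_\xi$ is well-founded of rank $\kappa$. Let $(S_\xi,b_\xi)$ be the least pair in $\HOD_Z$ so that $S_\xi$ has length less than $\kappa$ and $R_\xi = B^{S_\xi}_{b_\xi}$.
\end{proof}

\section{The Game}\label{The Game}

Fix a code $S$ of length $\lambda < \kappa$ and an index $b < \lambda$. After adding $\omega$ copies of a basic open set at the end, assume that $\lambda$ is a limit ordinal. Write $B_c$ for $B^S_c$ and $B$ for $B_b$.

\begin{definition}
For $c < \lambda$, define $\varphi_c : \bbR \to \lambda$ as follows. If $x \in B_c$, then $\varphi_c(x) = c$. If $x \notin B_c$ and $S_c = (0,s)$, then $\varphi_c(x) = c+1$. If $x \notin B_c$ and $S_c = (1,u)$, then $\varphi_c(x)$ is the least $c' \in u$ with $x \in B_{c'}$.
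\end{definition}

Thus $x \in B_c$ if and only if $\varphi_c(x) = c$.

\begin{lemma}\label{limit lemma}
Suppose $y_n \to x$, and for every $c < \lambda$ the sequence $(\varphi_c(y_n) : n \in \omega)$ is eventually constant. Then for every $c < \lambda$, $x \in B_c$ if and only if $y_n \in B_c$ for all large $n$.
\end{lemma}

\begin{proof}
The truth value of $y_n \in B_c$ is eventually constant. Argue by induction on $c$. If $B_c$ is a basic open set, then it is clopen and the statement is clear. Suppose $S_c = (1,u)$.

If $y_n \in B_c$ for all large $n$, then for each $c' \in u$, $y_n \notin B_{c'}$ for all large $n$. So $x \notin B_{c'}$ for each $c' \in u$, and $x \in B_c$. Otherwise, the eventual value of $\varphi_c(y_n)$ is some $c' \in u$, and $y_n \in B_{c'}$ for all large $n$. Then $x \in B_{c'}$, so $x \notin B_c$.
\end{proof}

There may be uncountably many functions $\varphi_c$. On the reals below a fixed Turing degree, however, countably many of them carry all the information.

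\begin{definition}
For a Turing degree $d$, let $\sigma_d = \{y : y \leq_T d\}$. Each $\varphi_c$ induces an equivalence relation on $\sigma_d$, namely $\varphi_c(y) = \varphi_c(y')$. Let $I_d$ be the least subset of $\lambda$ so that

(i) for each equivalence relation which arises in this way, $I_d$ contains the least $c$ inducing it, and

(ii) if $c \in I_d$ and $y \in \sigma_d$, then $\varphi_c(y) \in I_d$.
\end{definition}

The equivalence relations in (i) form a wellorderable family of relations on a countable set. By Fact \ref{basic facts}(ii), there are only countably many. So $I_d$ is countable. Note that $0 \in I_d$.

Let $\eta$ be the order type of the ultraproduct $\prod_d (I_d,<)$ by the cone filter. This is a wellordering by $\DC$ and countable completeness. Ordinals below $\eta$ will be identified with elements of the ultraproduct. If $\xi < \eta$, then $\xi(d)$ denotes the value at $d$ of a function representing $\xi$. The ordinal $\eta$ depends only on $S$.

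\begin{lemma}\label{eta small}
$\eta < \kappa$.
\end{lemma}

\begin{proof}
Write $[z]$ for the Turing degree of $z$. Consider the pairs $(z,w)$ so that $w = (w_n : n \in \omega)$ is a sequence from $A$ and $I_{[z]} = \{\pi(w_n) : n \in \omega\}$. This is a bounded property. By Lemma \ref{bounded is Delta}, there is a function $F$ with graph in $\bDelta$ so that $I_{[z]} = \{\pi(F(z)_n) : n \in \omega\}$ for all $z$.

Let $K$ be the set of pairs $(P,n)$ so that $P$ is a pointed perfect tree and, for $z \in [P]$, the ordinal $\pi(F(z)_n)$ depends only on $[z]$. Each $(P,n) \in K$ defines a function $h_{P,n}$ on the cone above $P$, with $h_{P,n}(d) \in I_d$.

Let $h$ be any function with $h(d) \in I_d$ for all $d$. The sets $\{z \in {}^\omega 2 : h([z]) = \pi(F(z)_n)\}$ for $n \in \omega$ cover ${}^\omega 2$. So one of them is cofinal in the Turing degrees, and it contains $[P]$ for a pointed perfect tree $P$. For the corresponding $n$, $(P,n) \in K$ and $h(d) = h_{P,n}(d)$ for almost all $d$.

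Put $(P,n)$ below $(P',n')$ when $h_{P,n}(d) < h_{P',n'}(d)$ for almost all $d$. This relation on $K$ is defined by a bounded property, so it is in $\bDelta$. It is well-founded, and $K$ maps onto $\eta$ so that the relation is the pullback of $<$. By Fact \ref{limit of Suslin}(i), $\eta < \kappa$.
\end{proof}

\begin{definition}\label{the game}
The game $G^{S,b}$ is played as follows:
$$\begin{matrix}
\xi_0 & {} & \xi_1 & {} & \cdots & \xi_n & {} \\
\hline
{} & x(0), \alpha_0 & {} & x(1), \alpha_1 & \cdots & {} & x(n), \alpha_n
\end{matrix}$$
The rules are:

\noindent (1) Player 1 plays $\xi_n < \eta$. Player 2 plays $x(n) \in \omega$ and $\alpha_n < \eta$.

\noindent (2) After Player 2's move in round $n$, for almost all $d$ there must be a $y \in B \cap \sigma_d$ so that $y \res (n+1) = x \res (n+1)$ and $\varphi_{\xi_i(d)}(y) = \alpha_i(d)$ for all $i \leq n$.

An infinite play which obeys the rules is said to produce the real $x$.
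\end{definition}

Rule (2) does not depend on the choice of representing functions. Player 1 asks for values of the functions $\varphi_c$ at $x$, and Player 2 must give answers which are consistent with membership in $B$. A winning condition will be attached in Theorem \ref{local trees}.

\begin{lemma}\label{game lemma}
(i) If $x \in B$, then against any moves of Player 1, Player 2 can obey the rules forever and produce $x$.

(ii) Player 2 has no strategy which always obeys the rules and always produces a real outside $B$.
\end{lemma}

\begin{proof}
For (i), Player 2 lets $\alpha_n$ be represented by $d \mapsto \varphi_{\xi_n(d)}(x)$. This value lies in $I_d$ whenever $x \leq_T d$. Rule (2) is witnessed by $y = x$.

For (ii), suppose that $\Sigma$ is such a strategy. For each degree $d$, define an auxiliary game $K_d$ between two players, Challenger and Builder. In round $n$, Challenger plays $c_n \in I_d$, and then Builder plays $a_n \in I_d$ and $\xi_n < \eta$. Let $x(0), \ldots, x(n)$ be the integers that $\Sigma$ plays against $\xi_0, \ldots, \xi_n$. Builder must ensure that there is a $y \in B \cap \sigma_d$ with
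$$y \res (n+1) = x \res (n+1) \quad \text{and} \quad \varphi_{c_i}(y) = a_i \text{ for all } i \leq n.$$
Builder wins if this is maintained forever.

\medskip
\noindent\underline{Claim}: For no $d$ does Builder have a winning strategy in $K_d$.

Proof of Claim: Let Challenger enumerate $I_d$ against a winning strategy for Builder. Let $y_n \in B \cap \sigma_d$ be a witness for round $n$. Then $y_n \to x$, and $\varphi_c(y_n)$ is eventually constant for each $c \in I_d$. Every $\varphi_c$ with $c < \lambda$ induces the same equivalence relation on $\sigma_d$ as some $\varphi_{c'}$ with $c' \in I_d$. So $\varphi_c(y_n)$ is eventually constant for every $c < \lambda$. By Lemma \ref{limit lemma}, $x \in B$. But $x$ is produced by $\Sigma$ against $(\xi_n : n \in \omega)$. This contradiction proves the Claim.

\medskip
The game $K_d$ is open for Challenger, and its moves are ordinals. So Challenger has a winning strategy $\tau_d$ which is uniformly definable from $K_d$: play the least move that decreases the rank of the position.

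Now construct a play of $G^{S,b}$ against $\Sigma$, together with functions $d \mapsto c_n(d)$ and $d \mapsto a_n(d)$ representing $\xi_n$ and $\alpha_n$. Suppose the first $n$ rounds have been constructed. Assume inductively that for almost all $d$, the sequence
$$p_n(d) = ((c_i(d), a_i(d), \xi_i) : i < n)$$
is a position of $K_d$ which follows $\tau_d$ and in which Builder has not lost. For these $d$, let $c_n(d)$ be the move of $\tau_d$ at $p_n(d)$. For the other $d$, let $c_n(d) = 0$. Let $\xi_n$ be represented by $d \mapsto c_n(d)$. Let $(x(n),\alpha_n)$ be the answer of $\Sigma$, and choose a function $d \mapsto a_n(d)$ representing $\alpha_n$. Since $\Sigma$ obeys rule (2), Builder has not lost at $p_{n+1}(d)$ for almost all $d$. So the construction continues, and by $\DC$ it can be carried through all $n$.

By countable completeness, there is a single $d$ which works for every $n$. For this $d$, the positions $p_n(d)$ form an infinite play of $K_d$ which follows $\tau_d$ and which Builder wins. This is a contradiction.
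\end{proof}

Let $((S_\xi,b_\xi) : \xi < \kappa)$, $R_\xi$, and $R$ be as in Theorem \ref{global codes}. Let $\eta_\xi < \kappa$ be the ordinal $\eta$ associated with $S_\xi$. The next theorem uses a single determined game to choose trees for many $\xi$ at once.

\begin{theorem}\label{local trees}
For every $\lambda < \kappa$ there is a sequence $(T_\xi : \xi < \lambda)$ so that each $T_\xi$ is a tree on $\omega \times \eta_\xi$ and
$$R_\xi \subseteq p[T_\xi] \subseteq R.$$
\end{theorem}

\begin{proof}
Let $R_{<\lambda} = \bigcup_{\xi < \lambda} R_\xi$. This set is in $\bDelta$, so it is Suslin and co-Suslin.

Consider the following game. Player 2 opens with an ordinal $\xi < \lambda$. The players then play $G^{S_\xi,b_\xi}$. The first player to break a rule loses. If no rule is broken and $x$ is produced, then Player 1 wins if and only if $x \in R_{<\lambda}$.

The moves can be taken to be ordinals below $\kappa$. The winner is decided by the real $x$ together with a sequence of flags recording, after each move, which player if any was the first to break a rule. This information is a continuous function of the play, and the set of outcomes won by Player 1 is in $\bDelta$. By Fact \ref{ordinal determinacy}, the game is determined.

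A winning strategy for Player 2 would open with some $\xi$. It would then always obey the rules of $G^{S_\xi,b_\xi}$ and produce a real outside $R_{<\lambda}$, hence outside $R_\xi$. This contradicts Lemma \ref{game lemma}(ii). So Player 1 has a winning strategy $\tau$.

For $\xi < \lambda$, let $T_\xi$ consist of the pairs $(x \res n, (\alpha_0, \ldots, \alpha_{n-1}))$ which are legal sequences of answers to $\tau$ after the opening move $\xi$. By Lemma \ref{game lemma}(i), $R_\xi \subseteq p[T_\xi]$. Since $\tau$ is winning, $p[T_\xi] \subseteq R_{<\lambda} \subseteq R$.
\end{proof}

\section{Suslin Cardinals and $\AD^+$}\label{Main}

The standing assumptions of the last three sections are now dropped.

\begin{theorem}\label{gluing implies Suslin}
Assume $\ZF + \AD + \DC_\bbR$. Let $\kappa < \Theta$ be a limit of Suslin cardinals. If $\bDelta_\kappa$ has the gluing property, then $\kappa$ is a Suslin cardinal.
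\end{theorem}

\begin{proof}
Let $P$ be a prewellordering of $\bbR$ of length $\kappa$. The model $L(P,\bbR)$ satisfies $\ZF + \AD + \DC$. By Fact \ref{coding}, it contains every subset of $\kappa$. So it has the same $\lambda$-Suslin sets as $V$ for every $\lambda \leq \kappa$, and $\bDelta_\kappa$ has the gluing property there. Hence one may assume $\DC$, and the results of Sections \ref{Compactness}, \ref{Codes}, and \ref{The Game} apply.

Apply Theorem \ref{compactness} to sequences $(T_\xi : \xi < \kappa)$ where $T_\xi \subseteq {}^{<\omega}(\omega \times \eta_\xi)$. These sets are identified with subsets of ordinals less than $\kappa$ which depend only on $\xi$. Let $\Phi_\beta$ state that
\begin{quote}
$T_\beta$ is a tree, $R_\beta \subseteq p[T_\beta]$, and $\bigcup_{\xi \leq \beta} p[T_\xi]$ is a well-founded relation.
\end{quote}
This is a bounded property, since $R_\beta \in \bDelta_\kappa$ and well-foundedness means that no real codes an infinite descending sequence. As $R$ is well-founded, Theorem \ref{local trees} shows that for every $\lambda < \kappa$ the properties $\Phi_\beta$ for $\beta < \lambda$ can be satisfied together. So there is a sequence $(T_\xi : \xi < \kappa)$ which satisfies all of them.

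Let $R^* = \bigcup_{\xi < \kappa} p[T_\xi]$. This relation is $\kappa$-Suslin. Since $\kappa$ is regular and uncountable, an infinite descending sequence in $R^*$ would lie in $\bigcup_{\xi \leq \beta} p[T_\xi]$ for some $\beta < \kappa$. So $R^*$ is well-founded. It contains $R$, so its rank is at least $\kappa$. By the Kunen--Martin theorem, $R^*$ is not $\lambda$-Suslin for any $\lambda < \kappa$. Hence $\kappa$ is a Suslin cardinal.
\end{proof}

\begin{theorem}\label{main theorem}
Assume $\ZF + \AD + \DC_\bbR$. The following are equivalent:

(i) $\AD^+$.

(ii) Every thin equivalence relation on $\bbR$ with all Suslin classes is Suslin.

(iii) If $\bbR$ is partitioned into a wellordered family of Suslin and co-Suslin sets, then every union of pieces is Suslin.

(iv) Either every set is Suslin, or the Suslin and co-Suslin sets form the self-dual part of an inductive-like pointclass.
\end{theorem}

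\begin{proof}
Assume (i). Then (iii) and (iv) follow from Fact \ref{consequences of AD+}(i). Let $E$ be thin with all Suslin classes. By Fact \ref{consequences of AD+}(ii), $E$ is a wellordered union of the Suslin sets $C \times C$, where $C$ ranges over the classes. So $E$ is Suslin, and (ii) holds.

Now assume that (i) fails. By Fact \ref{Steel-Woodin}, the supremum $\kappa$ of the Suslin cardinals is less than $\Theta$ and is not a Suslin cardinal. So $\bDelta_\kappa$ is the class of all Suslin sets, and it is closed under complements. By Theorem \ref{gluing implies Suslin}, it does not have the gluing property. Fix a partition $(P_\xi : \xi < \gamma)$ of $\bbR$ into sets in $\bDelta_\kappa$ and a set $Y \subseteq \gamma$ so that $B = \bigcup_{\xi \in Y} P_\xi$ is not Suslin. This shows that (iii) fails.

Let $E$ be the equivalence relation on $\bbR \times 2$ whose classes are the nonempty sets among
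$$P_\xi \times 2 \quad (\xi \in Y), \qquad\qquad P_\xi \times \{0\}, \ \ P_\xi \times \{1\} \quad (\xi \notin Y).$$
All classes of $E$ are Suslin. They are wellordered, so $E$ is thin by Fact \ref{basic facts}(ii). Since $x \in B$ if and only if $(x,0) \mathrel{E} (x,1)$, the relation $E$ is not Suslin. As $\bbR \times 2$ is homeomorphic to $\bbR$, (ii) fails.

Finally, suppose $\bDelta_\kappa$ were the self-dual part of an inductive-like pointclass $\bGamma$. Both $B$ and $\neg B$ are wellordered unions of sets in $\bDelta_\kappa$. By Fact \ref{closure under unions}, both would be in $\bGamma$, and so $B \in \bDelta_\kappa$. This is a contradiction. Since $B$ is not Suslin, (iv) fails.
\end{proof}

\begin{corollary}\label{inductive-like corollary}
Assume $\ZF + \AD + \DC_\bbR$. If $\bGamma$ is inductive-like and every set in $\bGamma \cap \check\bGamma$ is Suslin, then every set in $\bGamma$ is Suslin.
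\end{corollary}

\begin{proof}
Suppose $B \in \bGamma$ is not Suslin. If $C$ is Suslin and co-Suslin, then $B$ is reducible to neither $C$ nor $\neg C$. By Wadge's lemma, both $C$ and $\neg C$ are reducible to $B$. So $\bGamma \cap \check\bGamma$ is exactly the class of Suslin and co-Suslin sets. By Theorem \ref{main theorem}, $\AD^+$ holds.

Since $\bGamma$ has the prewellordering property, $B$ is a wellordered union of sets in $\bGamma \cap \check\bGamma$. By Fact \ref{consequences of AD+}(i), $B$ is Suslin. This is a contradiction.
\end{proof}

The method does not extend to the remaining case as it stands. If $(P_\xi : \xi < \kappa)$ partitions $\bbR$ into nonempty sets in $\bDelta_\kappa$, then the properties ``$Y_0$ codes a real outside $P_\beta$'' show that the conclusion of Theorem \ref{compactness} is false. By Theorem \ref{main theorem}, what is left of Question \ref{Woodin question} is exactly the following:

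\begin{question}
Assume $\ZF + \AD + \DC_\bbR$. Can $\bbR$ be partitioned into a wellordered family of Suslin and co-Suslin sets so that some union of pieces is not Suslin?
\end{question}

\end{document}
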